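\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hcentering,hscale=0.71,vscale=0.73]{geometry}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Dimension-Free Rounding in Lattices}
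\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11H31; Secondary 11J20, 32U05, 52C07, 90C10}
\keywords{Lattice-free convex body, covering radius, stable lattice,
Kronecker's theorem, core points, integer linear programming}

\begin{abstract}
Let $\Lambda$ be a lattice in Euclidean space, and let $\delta(\Lambda)$
be the largest normalized determinant of a lattice projection of
$\Lambda$. We show that a convex body meets every translate of $\Lambda$
as soon as it carries a probability distribution which changes little,
in total variation, under shifts of length $\delta(\Lambda)$. The constant
does not depend on the dimension. In particular, every point can be
rounded to $\Lambda$ with an error of at most $63\,\delta(\Lambda)$ in
each coordinate. This extends the lattice form of the Koml\'os bound from
lattices with short generators to all stable lattices. It also yields a
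quantitative Kronecker theorem whose bounds do not depend on the number
of frequencies. For integer programs with a rationally irreducible
symmetry group, the rounding error is controlled by a single determinant.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a lattice in $\R^d$ and $K$ a convex body. Integer
convex optimization asks whether $K$ contains a point of $\Lambda$, and
one would like to know in what sense $K$ must be small when it does not.
For symmetric problems this leads to \emph{core points}, the vertices of
lattice-free orbit polytopes. Herr, Rehn and Sch\"urmann~\cite{HRS}
proved that core points lie close to invariant subspaces. Ladisch and
Sch\"urmann~\cite{LS} combined this with Dirichlet's unit theorem to show
that a QI-group has finitely many core points up to normalizer
equivalence. They also proposed using units to make a symmetric integer
program round, and hence easy. The estimates behind these results depend
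on the dimension and on the group.

In this paper we ask how accurately a point can be rounded to a lattice,
and we give a bound with an absolute constant. No symmetry is needed.
The lattice enters only through the number
\[
 \delta(\Lambda)=\max\,(\det\Lambda')^{1/k},
\]
where $\Lambda'$ runs through the orthogonal projections of $\Lambda$
that are lattices of some rank $k\geq1$. The lattice is \emph{stable}
when $\delta(\Lambda)=\det\Lambda=1$.

In Theorem~\ref{t:main} we prove the following. Let $X$ be a bounded
random vector with mean zero. Suppose that, for all $v$, the total
variation distance between $X$ and $X+v$ is at most
$\|v\|/(40\,\delta(\Lambda))$. Then for every convex function $\phi$ and
every $x$ in the span of $\Lambda$ there is a $z\in\Lambda$ with
$\phi(x-z)\leq\E\phi(X)$.

For example, a product distribution on a cube gives
\begin{equation}\label{e:cube}
 \min_{z\in\Lambda}\|x-z\|_\infty\leq 63\,\delta(\Lambda).
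\end{equation}
So the covering radius of a stable lattice of full rank in the maximum
norm always lies between $1/2$ and $63$. Another consequence is a form of
Kronecker's approximation theorem. If real numbers
$\theta_1,\dots,\theta_n$ satisfy no nontrivial integer relation with
coefficients of absolute value less than $M$, then the line
$\R(\theta_1,\dots,\theta_n)$ passes within $63/M$ of every point of
$\R^n/\Z^n$, however large $n$ is. The bounds of Banaszczyk~\cite{Ban}
and of Gonek and Montgomery~\cite{GM} for this problem contain a factor
$\log n$.

As far as we know, all earlier bounds of the type~\eqref{e:cube} grow
with the dimension. Kannan and Lov\'asz~\cite{KL} bounded covering radii
by volumes of projections. After the work of Regev and
Stephens-Davidowitz~\cite{RSD} on stable lattices and of Reis and
Rothvoss~\cite{RR}, the optimal logarithmic order of that bound was
obtained in~\cite{Flat}, together with a linear flatness theorem. For the
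cube it gives $O(\log d)$. Letwin, Reis and Rothvoss~\cite{LRR} bound the
covering radii of lattices with $\delta(\Lambda)\leq1$ by means of
strongly log-concave measures. A bound by Gaussian expectations, however,
cannot be smaller than $\sqrt{\log d}$ in order for the cube.

When $\Lambda$ is generated by vectors of length at most $1$, a constant
bound on the rounding error is the lattice form of the Koml\'os
problem~\cite{BS}. The Koml\'os problem was solved recently by Guo, Fang
and Lu~\cite{GFL}; see also Karingula and Lovett~\cite{KaLo}. The total
variation hypothesis, and the idea of meeting it with a product density
on the cube, are taken from their work. Their arguments handle one short
vector at a time. A stable lattice may have no nonzero vector shorter
than a constant times $\sqrt d$, and a different method is needed.

We find lattice points from plurisubharmonic functions with an isolated
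nonintegrable singularity. This strategy is familiar from Fujita's
freeness conjecture~\cite{AS,OAI}, and we claim no novelty for it. We also
borrow divisors of basis type~\cite{FO} and their minimal
centers~\cite{Zh}. The main new point is that total variation survives
each reduction of the dimension without loss. To exploit this we prove an
isoperimetric inequality for families of linear subspaces.

Section~\ref{s:defs} contains definitions and examples.
Section~\ref{s:weights} collects elementary facts about weighted orders of
vanishing. In Section~\ref{s:cover} we derive a covering criterion from
them, and in Section~\ref{s:iso} we prove the isoperimetric inequality.
These two sections are independent. They are combined in
Section~\ref{s:main}. In Section~\ref{s:app} we return to symmetric
integer programs and core points.

\section{Stable lattices and slowly varying distributions}\label{s:defs}

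Throughout, $\Lambda\subset\R^d$ is a lattice of rank $n\geq1$, its real
span is $F$, and $\Lambda^*\subset F$ is the dual lattice. We write
$\|\cdot\|$ for the Euclidean norm. A subspace $Z\leq F$ is
\emph{$\Lambda^*$-rational} if it is spanned by vectors of $\Lambda^*$.
The orthogonal projection of $\Lambda$ to such a subspace is the lattice
dual to $\Lambda^*\cap Z$. So the following agrees with the introduction.

\begin{defi}
We let $\delta(\Lambda)$ be the maximum of $(\det\Gamma)^{-1/k}$ over all
sublattices $\Gamma\subseteq\Lambda^*$ of all ranks $k\geq1$.
\end{defi}

If $\Lambda$ is generated by vectors of length at most $1$, then so are
its projections, and $\delta(\Lambda)\leq1$ by Hadamard's inequality.
Here are two more sources of bounds.

\begin{lemm}\label{l:delta}
\begin{enumerate}
\item[(a)] If $\|w\|_\infty\geq\lambda>0$ for all nonzero
$w\in\Lambda^*$, then $\delta(\Lambda)\leq1/\lambda$.
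\item[(b)] If a group of orthogonal maps preserves $\Lambda$ and acts
irreducibly on $\mathbb{Q}\Lambda$, then
$\delta(\Lambda)=(\det\Lambda)^{1/n}$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Vaaler's theorem~\cite{Va}, a central $k$-dimensional section of
$(-\lambda,\lambda)^d$ has volume at least $(2\lambda)^k$. Minkowski's
theorem then gives $\det\Gamma\geq\lambda^k$, which is~(a). Among the
sublattices $\Gamma$ attaining the maximum there is a unique largest one,
the first step of the canonical filtration~\cite{Gr}. It is invariant, so
in case~(b) it equals $\Lambda^*$.
\end{proof}

\begin{defi}
For a random vector $X$ in $\R^d$, put
\[
 \kappa(X)=\sup_{0\neq v\in F}\frac{d_{TV}(X,X+v)}{\|v\|},
\]
where $d_{TV}(X,Y)=\sup_A|\Pr(X\in A)-\Pr(Y\in A)|$.
\end{defi}

If $X$ has a Lipschitz density $f$, then
\[
 d_{TV}(X,X+v)\leq\frac12\int|\partial_vf|
 \leq\frac12\Big(\int\frac{(\partial_vf)^2}{f}\Big)^{1/2}.
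\]

\begin{example}\label{ex:cube}
For $f=\prod_i\cos^2(\pi x_i/2)$ on $[-1,1]^d$, the last integral equals
$\pi^2\|v\|^2$. Thus $\kappa(X)\leq\pi/2$ in every dimension.
\end{example}

\begin{example}\label{ex:simplex}
Let $F=\one^\perp$, where $\one=(1,\dots,1)^t$. Let $f$ be proportional to
$\prod_ix_i^2$ on the simplex $\{x\geq0,\ \sum x_i=1\}$. With
$c=(3d-1)(3d-2)$ we have $\E X_i^{-2}=c/2$ and $\E(X_iX_j)^{-1}=c/4$ for
$i\neq j$. So the integral equals $c\|v\|^2$ for $v\in F$, and
$\kappa(X)\leq3d/2$.
\end{example}

\section{Preliminaries on weightings}\label{s:weights}

Let $E$ be a complex vector space of dimension $n$. A \emph{weighting}
$\xi$ of $E$ consists of linear coordinates $x_1,\dots,x_n$ and real
weights $\xi_i\geq0$. The monomial $x^u$ has weight $\sum\xi_iu_i$. For an
entire function $f\neq0$, let $\xi(f)$ be the least weight occurring in
its Taylor series, and let $\ini_\xi f$ be the sum of the terms of that
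weight. We put $|\xi|=\sum\xi_i$. The \emph{center} of $\xi$ is the
subspace on which all coordinates of positive weight vanish. For a
coordinate subspace $Z$, the coordinates not vanishing on $Z$ form a
weighting $\xi|_Z$.

The function $f\mapsto\xi(f)$ depends only on the filtration it induces
on linear forms, and we identify weightings with the same filtration. Any
two filtrations of a finite-dimensional space have a common compatible
basis. Hence two weightings can be written in the same coordinates and
added there. The center of the sum is the intersection of the centers.

Let $V$ be a space of entire functions with basis $f_1,\dots,f_N$. Define
\[
 P_V(z_1,\dots,z_N)=\det(f_i(z_j)),\qquad s(V,\xi)=\xi(P_V),
\]
where each $z_j\in E$ carries the weighting $\xi$. Let $\ini_\xi V$ be the
span of the initial forms of the elements of $V$. A basis is
\emph{$\xi$-adapted} if it is compatible with the filtration of $V$ by
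the values of $\xi$.

\begin{lemm}\label{l:s}
Let $\xi$ and $\eta$ be weightings in the same coordinates.
\begin{enumerate}
\item[(a)] We have $s(V,\xi)\geq\sum\xi(f_i)$. For a $\xi$-adapted basis
equality holds, and the $\ini_\xi f_i$ form a basis of $\ini_\xi V$.
\item[(b)] $s(V,\xi+\eta)\geq s(V,\xi)+s(V,\eta)$.
\item[(c)] $s(V,\xi+\eps\eta)=s(V,\xi)+\eps\,s(\ini_\xi V,\eta)$ for all
small $\eps>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
The two inequalities are clear. The initial forms of an adapted basis are
linearly independent and span $\ini_\xi V$. Their determinant is therefore
nonzero, and it is the initial form of $P_V$. This gives~(a). It also
gives~(c), since the other terms of $P_V$ have $\xi$-weight larger by a
fixed amount.
\end{proof}

For a finite nonempty set $S$ of linear forms, let $V(S)$ be the span of
the functions $e^\alpha$, $\alpha\in S$. The \emph{Newton polytope}
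$\Newt f$ of $f\in V(S)$ is the convex hull of the exponents occurring
in~$f$. From now on $E=F\otimes\C$, and we regard vectors of $F$ as linear
forms on $E$. Restriction to $Z\otimes\C$ then corresponds to orthogonal
projection to $Z$.

\begin{lemm}\label{l:exp}
Let $S\subset\Lambda$ have $N$ elements.
\begin{enumerate}
\item[(a)] In fixed coordinates, $s(V(S),\xi)$ is a minimum of finitely
many linear functions of the weights. As the coordinates vary, only
finitely many such minima occur.
\item[(b)] The value $s(V(S),\xi)$ is unchanged when a field automorphism
of $\C$ is applied to the coordinates $x_i\in\Lambda\otimes\C$.
\item[(c)] Let $Z$ be a coordinate subspace on which the elements of $S$
have distinct restrictions. Suppose the weight of each coordinate
vanishing on $Z$ exceeds $N$ times the weight of each coordinate not
vanishing on $Z$. Then $s(V(S),\xi)=s(V(S|_Z),\xi|_Z)$. In particular,
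$s(V(S),\xi)=0$ if $S$ restricts injectively to the center of $\xi$.
\end{enumerate}
\end{lemm}

\begin{proof}
The coefficient of $x^u$ in $e^\alpha$ is $\alpha^u/u!$, where $\alpha^u$
is a monomial in the coefficients of $\alpha$. So the coefficients of
$P_{V(S)}$ are nonzero multiples of the determinants
$\det(\alpha^{u_j})_{\alpha,j}$. This shows~(b).

If $u$ has degree at least $N$, then a chain of $N+1$ divisors of
$\alpha^u$ is linearly dependent on $S$. Multiplying a dependence by a
suitable monomial expresses $\alpha^u$, as a function on $S$, through its
proper divisors. Hence only terms with all $u_j$ of degree less than $N$
matter, and~(a) follows. For the same reason, a nonzero sum of $N$
exponentials vanishes at $0$ to order less than $N$. Applied to $f|_Z$,
this gives $\xi(f)=\xi(f|_Z)$ for all nonzero $f\in V(S)$, and thus~(c).
\end{proof}

\section{A covering criterion}\label{s:cover}

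\begin{thm}\label{t:crit}
Let finitely many finite sets $S_a\subset\Lambda$ and numbers $c_a\geq0$
be given. Suppose that
\begin{equation}\label{e:semi}
 \sum_ac_a\,s(V(S_a),\eta)\leq|\eta|
\end{equation}
for all weightings $\eta$, with equality for a weighting $\xi$ whose
weights are all positive. Let $(f_{a,i})_i$ be a $\xi$-adapted basis of
$V(S_a)$. Then the polytope
\[
 Q=\sum_ac_a\sum_i\Newt f_{a,i}
\]
satisfies $Q+\Lambda=F$.
\end{thm}

We shall show that $\prod|f_{a,i}|^{-2c_a}$ is exactly on the border of
integrability at $0$, and then solve a $\bar\partial$-equation. In
general, integrability has to be tested on all divisors of a resolution.
The next lemma says that for translation invariant spaces, weightings are
enough. Its proof uses the description of divisors by sets of
jets~\cite{ELM}. Fix coordinates for $\xi$, and call a polynomial
\emph{homogeneous} if all its terms have the same weight.

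\begin{lemm}\label{l:lc}
Let $W_a$ be finite-dimensional spaces of polynomials, each closed under
differentiation and spanned by homogeneous polynomials. Suppose that
$\sum c_as(W_a,\eta)\leq|\eta|$ for every weighting $\eta$ whose
coordinates are homogeneous. Then for any bases $(g_{a,i})_i$ of the
$W_a$ and any $0<\tau<1$, the function $\prod|g_{a,i}|^{-2\tau c_a}$ is
locally integrable.
\end{lemm}

\begin{proof}
By Hironaka's theorem there is a proper birational morphism
$\sigma\colon Y\to E$, with $Y$ smooth, such that the zeros of the
$g_{a,i}\circ\sigma$ and of the Jacobian form a divisor with simple normal
crossings. Let $D$ be a component. Let $A-1$ be the order of the Jacobian
along $D$, and put $\rho_a=\sum_i\ord_D(g_{a,i}\circ\sigma)$. It suffices
to show $\sum c_a\rho_a\leq A$. For this we find a weighting $\eta$ with
homogeneous coordinates such that $|\eta|\leq A$ and
$s(W_a,\eta)\geq\rho_a$ for all $a$.

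Choose an integer $M$ larger than $A$ and all $\rho_a$. Put
$R=\C[t]/(t^M)$ and $J=E\otimes R$. Call a subset $B\subseteq J$
\emph{good} if $t^{\rho_a}$ divides $P_{W_a}(\gamma_1,\gamma_2,\dots)$ for
all $a$ and all $\gamma_j\in B$. Translations act unipotently on $W_a$, so
$P_{W_a}$ is invariant under simultaneous translation of its arguments.
Hence translates of good sets are good. Fix $\omega>\max\xi_i$, and give
the coefficient of $t^l$ in the $i$th coordinate of $J$ the weight
$\xi_i+l\omega$. For $\eps>0$, let $h_\eps$ multiply each coordinate of
$J$ by $\eps$ raised to its weight. As $P_{W_a}$ is homogeneous, $h_\eps$
also maps good sets to good sets.

Take local coordinates $y_1,\dots,y_n$ at a general point of
$D=\{y_1=0\}$. Composition with $\sigma$ defines a holomorphic map $\Psi$
from a neighborhood of $0$ in the $R$-module $tR\oplus R^{n-1}$ to $J$.
Its image is good, by the definition of $\rho_a$. Its differential at
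$\gamma$ is multiplication by the matrix $\sigma'(\gamma)$. For general
$\gamma$,the determinant of this matrix has order $A-1$ in $t$. So the image $L'$
of the differential is an $R$-submodule of $J$ of codimension at most~$A$.

Order the coordinates $w_1,w_2,\dots$ of $J$ by decreasing weight. We may
choose $\gamma$ so that, for each $j$, the first $j$ components of $\Psi$
have constant rank near $\gamma$. Let $I$ be the set of indices at which
this rank increases. By the rank theorem, the good set
$B=\operatorname{im}\Psi-\Psi(\gamma)$ contains the germ at $0$ of a graph
\[
 w_j=\chi_j(w_i\colon i\in I,\ i<j)\qquad(j\notin I),
\]
with tangent space $L'$. All weights are positive, and the arguments of
$\chi_j$ have at least the weight of $w_j$. Apply $h_\eps^{-1}$ and let
$\eps\to0$. Then $\chi_j$ converges to the part of its linear term that
involves variables of the same weight as $w_j$. So the graphs converge to
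a linear subspace $L$, which is also the limit of the submodules
$h_\eps^{-1}L'$. Thus $L$ is a good submodule of codimension at most $A$,
and it is the sum of its weight spaces. By the choice of $\omega$,
\[
 L=\bigoplus_{l<M}t^lL_l,\qquad L_0\subseteq L_1\subseteq\dots\subseteq E,
\]
where the $L_l$ are graded with respect to $\xi$.

Choose a homogeneous basis $e_1,\dots,e_n$ of $E$ compatible with this
chain. Let $\eta_i$ be the number of $l<M$ with $e_i\notin L_l$. This
defines a weighting in the dual coordinates, and
$|\eta|=\operatorname{codim}L\leq A$. For arbitrary $z_{ji}\in\C$, the
elements $\sum_iz_{ji}t^{\eta_i}e_i$ lie in $L$. Substituting them into
$P_{W_a}$ shows that all its terms have $\eta$-weight at least $\rho_a$.
\end{proof}

We need two results from complex analysis. For a plurisubharmonic
function $\varphi$ near $0$, let $c(\varphi)$ be the supremum of the
$\tau\geq0$ for which $e^{-2\tau\varphi}$ is integrable near $0$.

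\begin{thm}[Demailly and Koll\'ar {\cite[Theorem~0.2]{DK}}]\label{t:DK}
If plurisubharmonic functions $\varphi_j$ converge in
$L^1_{\mathrm{loc}}$ to the plurisubharmonic function $\varphi$, then
$c(\varphi)\leq\liminf c(\varphi_j)$.
\end{thm}

The second is H\"ormander's estimate on the Stein manifold
$\T=E/2\pi i\Lambda^*\cong(\C^*)^n$. Integrals refer to Haar measure.

\begin{thm}[{\cite[Chapter~5]{Dem}}]\label{t:Hor}
Let $\psi$ be plurisubharmonic on $\T$, and let $\vartheta$ be smooth and
strictly plurisubharmonic. Let $u$ be a smooth $\bar\partial$-closed
$(0,1)$-form with compact support and $\int|u|^2e^{-2\psi}<\infty$. Then
$u=\bar\partial h$ for some $h$ with
$\int|h|^2e^{-2\psi-2\vartheta}<\infty$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
Scale $\xi$ so that $|\xi|=1$. Then $\sum_{a,i}c_a\xi(f_{a,i})=1$. Put
$W_a=\ini_\xi V(S_a)$ and $g_{a,i}=\ini_\xi f_{a,i}$. A partial derivative
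of $\ini_\xi f$ is either zero or the initial form of the same derivative
of $f$. So $W_a$ is closed under differentiation, as for the spaces of de
Boor and Ron~\cite{dBR}. Apply~\eqref{e:semi} to $\xi+\eps\eta$ and use
Lemma~\ref{l:s}(c). This verifies the hypothesis of Lemma~\ref{l:lc}. Put
\[
 \varphi=\sum_{a,i}c_a\log|f_{a,i}|,\qquad
 \varphi_0=\sum_{a,i}c_a\log|g_{a,i}|,
\]
so that $c(\varphi_0)\geq1$. The functions
$\varphi(\eps^{\xi_1}x_1,\dots,\eps^{\xi_n}x_n)-\log\eps$ converge to
$\varphi_0$ in $L^1_{\mathrm{loc}}$. Theorem~\ref{t:DK} gives
$c(\varphi)\geq1$.

Fix $p\in F$ and a small $\eps>0$. With $b$ running through a basis of
$\Lambda$, define on $\T$
\[
 \psi=(1-\eps)\varphi+\frac{\eps}{\min\xi_i}\log\sum_b|e^b-1|
      -\langle p,\re z\rangle,\qquad
 \vartheta=\eps\sqrt{1+\|\re z\|^2}.
\]
Then $e^{-2\psi}$ is locally integrable on a punctured neighborhood of
$0$. Near $0$ we have $\psi\leq\log\rho+O(1)$, where
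$\rho=\max|x_i|^{1/\xi_i}$. The volume of $\{\rho\leq r\}$ is proportional
to $r^2$, so $e^{-2\psi}$ is not integrable at $0$.

Let $\chi$ be a smooth function supported in that neighborhood and equal
to $1$ near $0$. Apply Theorem~\ref{t:Hor} to $u=\bar\partial\chi$. The
solution $h$ is holomorphic near $0$, and integrability forces $h(0)=0$.
So $f=\chi-h$ is a nonzero holomorphic function on $\T$.

There is a constant $C$, independent of $\eps$, such that
$\psi+\vartheta\leq H(\re z)+O(1)$ on $\T$, where $H$ is the support
function of the closed $C\eps$-neighborhood of $Q-p$. Hence
$\int|f|^2e^{-2H(\re z)}<\infty$. Expand $f$ in the characters $e^\alpha$,
$\alpha\in\Lambda$. By Parseval's identity, some $\alpha\in\Lambda$
satisfies
\[
 \int_Fe^{2\langle\alpha,y\rangle-2H(y)}\,dy<\infty.
\]
This $\alpha$ lies within $C\eps$ of $Q-p$, since otherwise the integrand
would exceed $1$ on an open cone. Letting $\eps\to0$, we see that $Q-p$
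meets $\Lambda$.
\end{proof}

\section{Isoperimetry for families of subspaces}\label{s:iso}

In this section we assume $\delta(\Lambda)\leq1$. Let $Z$ be a
$\Lambda^*$-rational subspace of dimension $k\geq1$, and denote the
orthogonal projection to $Z$ by a bar. A \emph{family} $\W$ consists of a
finite-dimensional complex space $H$ and subspaces $W_y\leq H$ for
$y\in\bar\Lambda$, almost all zero. For $H'\leq H$ and $v\in\Lambda$, put
\[
 D(H')=\sum_y\dim(W_y\cap H'),\qquad
 b(\W,v)=\sum_y\dim\frac{W_y}{W_y\cap W_{y-\bar v}}.
\]
When $\dim H=1$, these are the size of a finite set and the size of its
boundary in the direction $\bar v$. A subspace $H'$ determines a subfamily
$(W_y\cap H')$ and a quotient family in $H/H'$.

\begin{thm}\label{t:iso}
There is a number $m_0$, depending only on $\Lambda$, with the following
property. For each $m\geq m_0$ and each $Z$ there is a random vector
$v\in\Lambda$ with $\E\|v\|\leq0.134\,m$ such that
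\[
 \E\,b(\W,v)\geq0.27\,D(H)
\]
for every family satisfying $D(H')\leq(m/7)^k\dim H'$ for all $H'\leq H$.
\end{thm}

The proof adapts the Fourier argument of Nash~\cite{Na} to projection
operators. The inner product comes from a standard case of the theorem of
Kempf and Ness~\cite{KN}, whose proof we include.

\begin{lemm}\label{l:metric}
Let $\nu=D(H)/\dim H$, and suppose $D(H')<\nu\dim H'$ whenever
$0<H'<H$. Then $H$ has a Hermitian inner product for which the orthogonal
projections $\Pi_y$ onto the $W_y$ satisfy $\sum_y\Pi_y=\nu I$.
\end{lemm}

\begin{proof}
Fix an inner product and bases of the $W_y$. For a traceless Hermitian
operator $A$, let $\Psi(A)$ be the sum of the logarithms of the Gram
determinants of these bases for the form $\langle e^A\cdot,\cdot\rangle$.
By the Cauchy--Binet formula, $t\mapsto\Psi(tA)$ is convex. Let
$a_1\leq a_2\leq\dots$ be the eigenvalues of $A\neq0$, and let $H_i$ be
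spanned by the first $i$ eigenvectors. The slope at $t=+\infty$ is
\[
 \sum_ia_i\big(D(H_i)-D(H_{i-1})\big)
 =\sum_{i<\dim H}(a_{i+1}-a_i)\big(\nu i-D(H_i)\big)>0.
\]
By compactness of the unit sphere, $\Psi>\Psi(0)$ outside some ball. So
$\Psi$ has a minimum. For the minimizing inner product, differentiation
gives $\sum\tr(B\Pi_y)=0$ for all traceless Hermitian $B$. Hence
$\sum\Pi_y$ is scalar, and its trace is $D(H)$.
\end{proof}

Put $\Gamma=\Lambda^*\cap Z$. The character group of $\bar\Lambda$ is the
torus $Z/\Gamma$, which we give total measure~$1$.

\begin{lemm}\label{l:gauss}
For $m\geq m_0(\Lambda)$ there is a symmetric random vector $v\in\Lambda$
with $\E\|v\|\leq0.134\,m$ such that
$\psi(\theta)=\E e^{2\pi i\langle\theta,v\rangle}$ is at most $0.37$
outside a subset of $Z/\Gamma$ of measure at most $0.57\,(7/m)^k$.
\end{lemm}

\begin{proof}
Put $r=m/(3\sqrt k)$ and write $v''=v-\bar v$. Choose $v\in\Lambda$ with
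probability proportional to $\exp(-\pi\|\bar v\|^2/r^2-\pi\|v''\|^2/r)$.
By Poisson summation, for $\theta\in F$,
\[
 \psi(\theta)=\frac{\sum_{w\in\Lambda^*}g(\theta+w)}
                   {\sum_{w\in\Lambda^*}g(w)},
 \qquad g(u)=\exp(-\pi r^2\|\bar u\|^2-\pi r\|u''\|^2).
\]
Since $g(\theta+w)+g(\theta-w)\geq2g(\theta)g(w)$, we have $\psi\geq g$.
Comparing second derivatives at $0$ gives
\[
 \E\|v\|^2\leq\frac{kr^2+nr}{2\pi}=\frac{m^2}{18\pi}+O(m),
\]
which proves the first claim.

For $r\geq1$ we have $g(u)\leq e^{-\pi r\|u\|^2}$. Therefore
$\psi(\theta)\leq\max_wg(\theta+w)+o(1)$ as $m\to\infty$, uniformly in
$\theta$ and $Z$. As $0.37>1/e$, every $\theta\in Z$ with
$\psi(\theta)>0.37$ has a $w\in\Lambda^*$ such that
\[
 \|\theta+\bar w\|\leq\frac1{r\sqrt\pi}
 \quad\text{and}\quad
 \|w''\|\leq\rho:=\frac1{\sqrt{\pi r}}.
\]
The vector $w''$ determines $w$ modulo $\Gamma$. So each possible $w''$
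accounts for a set of measure at most $r^{-k}/((k/2)!\,\det\Gamma)$.

We claim that, for large $m$, the set $B$ of possible $w''$ has at most
$\det\Gamma$ elements. This is clear if $B=\{0\}$, since
$\delta(\Lambda)\leq1$. Otherwise $B$ generates a lattice $\Gamma''$ of
some rank $j\geq1$. Its preimage in $\Lambda^*$ has determinant
$\det\Gamma\det\Gamma''\geq1$. Triangulate the convex hull of $B$, using
all points of $B$ as vertices. Each simplex has volume at least
$\det\Gamma''/j!$. Hence $|B|\leq(j+1)!\,(2\rho)^j\det\Gamma$, and the
claim follows because $\rho\to0$.

By Stirling's inequality and $18e<49$, the total measure is at most
\[
 \frac{r^{-k}}{(k/2)!}
 \leq\frac1{\sqrt{\pi k}}\Big(\frac{3\sqrt{2e}}m\Big)^k
 \leq0.57\Big(\frac7m\Big)^k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:iso}]
Take $v$ from Lemma~\ref{l:gauss}. We must show
\begin{equation}\label{e:overlap}
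 \E\sum_y\dim(W_y\cap W_{y-\bar v})\leq0.73\,D(H).
\end{equation}
Let $\nu\leq(m/7)^k$ be the maximum of $D(H')/\dim H'$ over $H'\neq0$. If
it is attained at a proper subspace $H'$, then the subfamily and the
quotient family both satisfy the hypothesis. The left side
of~\eqref{e:overlap} is at most the sum of the left sides for these two
families, and the right side is additive. By induction on $\dim H$, we may
thus assume that Lemma~\ref{l:metric} applies.

On $Z/\Gamma$, consider
\[
 w(\theta)=\sum_{y,y'}\tr(\Pi_y\Pi_{y'})\,
           e^{2\pi i\langle\theta,y-y'\rangle}.
\]
This is the squared Hilbert--Schmidt norm of
$\sum e^{2\pi i\langle\theta,y\rangle}\Pi_y$, so $w\geq0$. Its integral is
$D(H)$. Its coefficients are nonnegative, so $w\leq w(0)=\nu D(H)$. Since
$\dim(W_y\cap W_{y'})\leq\tr(\Pi_y\Pi_{y'})$, the left side
of~\eqref{e:overlap} is at most
\[
 \int w\psi\leq0.37\,D(H)+0.63\cdot\nu D(H)\cdot0.57\,(7/m)^k
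 \leq0.73\,D(H).\qedhere
\]
\end{proof}

We use the theorem in the following form, enlarging $m_0$ if necessary.

\begin{cor}\label{c:orders}
Let $m$ and $v$ be as in Theorem~\ref{t:iso}, and let $\W$ be any family.
The space $\bigoplus_yW_ye^y$ of $H$-valued functions on $Z\otimes\C$ has
a basis whose orders of vanishing at $0$ add up to at least
\[
 \Big(\frac{km}{7e}-k-1\Big)\Big(D(H)-\frac{\E\,b(\W,v)}{0.27}\Big).
\]
\end{cor}

\begin{proof}
Put $\nu=(m/7)^k$, and choose $H'$ maximizing $D(H')-\nu\dim H'$. Then
$\dim H'\leq D(H')/\nu$, and the quotient family satisfies the hypothesis
of Theorem~\ref{t:iso}. Passing to a quotient does not increase $b$.
Hence $D(H)-D(H')\leq\E\,b(\W,v)/0.27$.

The $H'$-valued functions in our space form a subspace of dimension
$D(H')$. For such a function, vanishing to order at least $j$ imposes at
most $\dim H'\cdot(j+k)^k/k!$ linear conditions. Put
$\Delta=(k!\,\nu)^{1/k}$. For a basis compatible with the order of
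vanishing, the orders therefore add up to at least
\[
 D(H')\sum_{j\geq1}\max\Big\{0,1-\Big(\frac{j+k}\Delta\Big)^k\Big\}
 \geq D(H')\Big(\frac{k\Delta}{k+1}-k-1\Big).
\]
Now use $(k!)^{1/k}\geq(k+1)/e$.
\end{proof}

\section{The rounding theorem}\label{s:main}

\begin{thm}\label{t:main}
Let $\Lambda\subset\R^d$ be a lattice with span $F$, and let $X$ be a
bounded random vector in $\R^d$ with
\[
 \kappa(X)\,\delta(\Lambda)\leq\frac1{40}.
\]
Then for every convex function $\phi\colon\R^d\to\R$ and every
$x\in\E X+F$ there is a $z\in\Lambda$ with
\[
 \phi(x-z)\leq\E\phi(X).
\]
In particular, every closed convex set containing the support of $X$
meets $x+\Lambda$.
\end{thm}

Here is an outline of the proof. We replace $X$ by weighted finite subsets
of $\Lambda$, and increase their coefficients until~\eqref{e:semi} becomes
an equality for some weighting. Then we project to the center of that
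weighting and continue. There may be $n$ such stages. But the directions
which survive until the last stage are used up at a uniform rate during
\emph{every} stage. So the total of the coefficients does not depend on
the number of stages.

In the next two lemmas we assume that $\delta(\Lambda)\leq1$ and that $m$
is large in terms of $\Lambda$. We identify a subspace of $F$ with its
complexification. Let $Z'$ be $\Lambda^*$-rational. Finitely many finite
subsets $T_a$ of the projected lattice $\Lambda|_{Z'}$, with coefficients
$c_a>0$, form a \emph{slow system} on $Z'$ if
\[
 \sum_ac_a|T_a|=1
 \quad\text{and}\quad
 \sum_ac_a\,\big|T_a\setminus(T_a+v|_{Z'})\big|\leq\frac{\|v\|}m
 \quad\text{for all }v\in\Lambda.
\]

\begin{lemm}\label{l:rate}
Let $(T_a,c_a)$ be a slow system on $Z'$. Let $\zeta$ be a weighting of
$Z'$ whose center $Z$ is $\Lambda^*$-rational of dimension $k\geq1$. In
the same coordinates, put $\eta_i=1$ if $\zeta_i=0$, and $\eta_i=0$
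otherwise. Then
\[
 \sum_ac_a\,s(\ini_\zeta V(T_a),\eta)\geq\frac{km}{40}.
\]
\end{lemm}

\begin{proof}
Let $x'$ be the coordinates of $\zeta$-weight zero and $x''$ the others.
Split each linear form on $Z'$ accordingly as $\alpha=\alpha'+\alpha''$,
and identify $\alpha'$ with $\alpha|_Z$. For $T=T_a$ and
$y\in\Lambda|_Z$, put
\[
 W_y=\ini_\zeta\operatorname{span}
     \{e^{\alpha''}\mid\alpha\in T,\ \alpha'=y\}.
\]
These are spaces of polynomials in $x''$. They form a family $\W$ in
$H=\sum W_y$, with $D(H)=|T|$. By counting dimensions,
$\ini_\zeta V(T)=\bigoplus W_ye^y$. On this space, $\eta$ is the order of
vanishing of an $H$-valued function of $x'$.

Let $v\in\Lambda$, regarded as a form on $Z'$. Let $U_y$ be spanned by the
$e^{\alpha''}$ with $\alpha\in T\cap(T+v)$ and $\alpha'=y$. All the $x''$
have positive weight, so multiplication by $e^{-v''}$ does not change
initial forms. Therefore $\ini_\zeta U_y\subseteq W_y\cap W_{y-v'}$.
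Summing over $y$ gives
\[
 b(\W,v)\leq|T\setminus(T+v)|.
\]
Apply Corollary~\ref{c:orders} to each $T_a$ and use Lemma~\ref{l:s}(a).
The sum in question is at least
\[
 \Big(\frac{km}{7e}-k-1\Big)\Big(1-\frac{0.134}{0.27}\Big).
\]
The second factor exceeds $1/2$, and $14e<40$.
\end{proof}

\begin{lemm}\label{l:greedy}
Let $(S_a,c_a)$ be a slow system on $F$. Then there are
$t_1,\dots,t_r\geq0$ with $\sum t_j\leq40/m$, and for each $j$ partitions
$S_a=\bigsqcup_lS_{a,j,l}$, such that the sets $S_{a,j,l}$ with the
coefficients $t_jc_a$ satisfy the hypotheses of Theorem~\ref{t:crit}.
\end{lemm}

\begin{proof}
We construct nonnegative functions $\Phi_j$ on weightings, starting with
$\Phi_0(\xi)=|\xi|$. Each will be $|\xi|$ minus a nonnegative combination
of functions $s(V(S),\xi)$ with $S\subset\Lambda$. Call $\xi$ \emph{tight}
for $\Phi_j$ if $\Phi_j(\xi)=0$. By Lemma~\ref{l:s}(b), sums of tight
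weightings are tight. So one of their centers, say $Z_{j+1}$, is contained
in all the others. By Lemma~\ref{l:exp}(b) it is invariant under all
automorphisms of $\C$. It is therefore $\Lambda^*$-rational, as one sees
from the reduced echelon basis of its annihilator. Note that $Z_1=F$.

Suppose that $\Phi_{j-1}$ is defined and $Z_j\neq0$. Let $n_a(y)$ be the
number of preimages in $S_a$ of $y\in\Lambda|_{Z_j}$. Consider the
nonempty sets $T_{a,j,l}=\{y\mid n_a(y)\geq l\}$, $l\geq1$. Partition
$S_a$ into sets $S_{a,j,l}$ which project bijectively onto them. Since
\[
 \sum_l\big|T_{a,j,l}\setminus(T_{a,j,l}+v|_{Z_j})\big|
 =\sum_y\max\{0,n_a(y)-n_a(y-v|_{Z_j})\}
 \leq|S_a\setminus(S_a+v)|,
\]
the $T_{a,j,l}$ with the coefficients $c_a$ form a slow system on $Z_j$.
Put
\[
 \Sigma_j(\xi)=\sum_{a,l}c_a\,s(V(S_{a,j,l}),\xi).
\]
Some vector of a fixed basis of $\Lambda$ has nonzero projection to $Z_j$,
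and its length is less than $m$. So not all $T_{a,j,l}$ are singletons,
and $\Sigma_j$ is not identically zero. Let $t_j$ be the infimum of
$\Phi_{j-1}/\Sigma_j$ over the weightings with $\Sigma_j>0$, and put
$\Phi_j=\Phi_{j-1}-t_j\Sigma_j$.

By Lemma~\ref{l:exp}(a), this infimum involves finitely many ratios of
nonnegative linear functions on polyhedral cones. So it is attained, say
at $\xi'$. By Lemma~\ref{l:exp}(c), $\Sigma_j$ vanishes on weightings
whose center contains $Z_j$. Hence every weighting that is tight for
$\Phi_{j-1}$ is tight for $\Phi_j$. Also $\xi'$ is tight for $\Phi_j$, and
its center does not contain $Z_j$. Thus $Z_{j+1}<Z_j$. After $r\leq n$
steps we reach $Z_{r+1}=0$. Then $\Phi_r\geq0$, with equality for a
weighting whose weights are all positive.

It remains to bound $\sum t_j$. For $j\leq r$, choose a weighting
$\xi^{(j)}$ with center $Z_j$ that is tight for $\Phi_r$. Put
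$\zeta^{(1)}=0$ and $\zeta^{(j)}=\zeta^{(j-1)}+\eps_j\xi^{(j)}$, adding in
common coordinates, with successively smaller $\eps_j>0$. Then
$\zeta=\zeta^{(r)}$ is tight and has center $Z_r$. If each $\eps_j$ is
small enough, every $Z_j$ is a coordinate subspace for $\zeta$, and the
condition on the weights in Lemma~\ref{l:exp}(c) holds at $Z_j$ with
$N=\max|S_a|$.

Let $k=\dim Z_r$, and let $\eta$ give weight $1$ to the $k$ coordinates of
$\zeta$-weight zero and weight $0$ to the others. For small $\eps$, the
same condition holds for $\zeta+\eps\eta$. By Lemmas~\ref{l:exp}(c),
\ref{l:s}(c) and~\ref{l:rate}, we get for every $j\leq r$
\[
 \Sigma_j(\zeta+\eps\eta)-\Sigma_j(\zeta)
 =\eps\sum_{a,l}c_a\,s\big(\ini_{\zeta|_{Z_j}}V(T_{a,j,l}),\eta|_{Z_j}\big)
 \geq\frac{\eps km}{40}.
\]
Therefore
\[
 0\leq\Phi_r(\zeta+\eps\eta)-\Phi_r(\zeta)
 \leq\eps k\Big(1-\frac m{40}\sum_jt_j\Big).\qedhere
\]
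\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By scaling, assume $\delta(\Lambda)=1$. Choose a full lattice $\Lambda_1$
in $F^\perp$. For a large integer $q$, round $qX$ to
$Y\in\Lambda\oplus\Lambda_1$ by taking integer parts in a fixed basis.
Then $Y$ has finite support and $\|Y/q-X\|=O(1/q)$. Rounding commutes with
lattice translations, so $d_{TV}(Y,Y+v)\leq\|v\|/m$ for $v\in\Lambda$,
where $m=40q$.

Let $0=p_0<p_1<\dots$ be the values of the probability mass function of
$Y$. For each $i\geq1$ and $w\in\Lambda_1$, take the set
$\{\alpha\in\Lambda\mid\Pr(Y=\alpha+w)\geq p_i\}$, if nonempty, with the
coefficient $p_i-p_{i-1}$. Call these data $S_a$, $c_a$ and $w_a$. The law
of $Y$ is the sum of the counting measures on the sets $S_a+w_a$, weighted
by the $c_a$, and
\[
 \sum_ac_a|S_a\setminus(S_a+v)|=d_{TV}(Y,Y+v).
\]
So we have a slow system. Apply Lemma~\ref{l:greedy}, which gives
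$\sum qt_j\leq1$. Let $\xi$ be the weighting required in
Theorem~\ref{t:crit}.

Put $\phi_a(\alpha)=\phi((\alpha+w_a)/q)$. For each part $S=S_{a,j,l}$,
choose a $\xi$-adapted basis of $V(S)$ which is also compatible with the
filtration by the sublevel sets of $\phi_a$. We can index it as
$(f_{a,j,\alpha})_{\alpha\in S}$ so that $\phi_a\leq\phi_a(\alpha)$ on
$\Newt f_{a,j,\alpha}$. Let $K_q$ be the set of all points
$p\in\E Y/q+F$ in the convex hull of the support of $Y/q$ with
$\phi(p)\leq\E\phi(Y/q)$. It is convex. By Jensen's inequality it contains
$\E Y/q$ and each of the polytopes
\[
 Q_j=\sum_ac_a\sum_{\alpha\in S_a}\frac{\Newt f_{a,j,\alpha}+w_a}q.
\]
Hence $K_q$ contains $\sum qt_jQ_j+(1-\sum qt_j)\,\E Y/q$. This is a
translate of the polytope $Q$ of Theorem~\ref{t:crit}. It follows that
$K_q+\Lambda=\E Y/q+F$.

So there is a $z_q\in\Lambda$ with $x-\E X+\E Y/q-z_q\in K_q$. The $z_q$
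are bounded, and some value $z$ occurs infinitely often. In the limit,
$\phi(x-z)\leq\E\phi(X)$. For the last assertion, let $\phi$ be the
distance from the given convex set.
\end{proof}

\begin{cor}\label{c:cube}
For every $x\in F$ there is a $z\in\Lambda$ with
$\|x-z\|_\infty\leq20\pi\,\delta(\Lambda)<63\,\delta(\Lambda)$.
\end{cor}

\begin{proof}
Multiply the random vector of Example~\ref{ex:cube} by
$20\pi\,\delta(\Lambda)$.
\end{proof}

For a stable lattice of full rank, comparing volumes shows that no bound
below $1/2$ is possible. Unlike~\cite{GFL}, the corollary does not
restrict the coefficients of $z$ to two values, so it does not contain the
signed form of the Koml\'os bound.

\begin{cor}\label{c:transfer}
Let $\Lambda$ have full rank in $\R^d$, and let $1\leq p,q\leq\infty$.
The product of the $\ell_p$ covering radius of $\Lambda$ and the least
$\ell_q$ norm of a nonzero vector of $\Lambda^*$ is at most
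$63\,d^{1/p+1/q}$.
\end{cor}

\begin{proof}
For $p=q=\infty$, combine Corollary~\ref{c:cube} with
Lemma~\ref{l:delta}(a). The other cases follow from
$\|x\|_p\leq d^{1/p}\|x\|_\infty$.
\end{proof}

\begin{cor}\label{c:kron}
Let $\theta\in\R^n$ and $M,\rho>0$. Suppose that
$|\langle h,\theta\rangle|\geq\rho$ for all $h\in\Z^n$ with
$0<\|h\|_\infty<M$. Then for every $\alpha\in\R^n$, each closed interval
of length $126/\rho$ contains a $t$ such that all the numbers
$t\theta_i-\alpha_i$ are within $63/M$ of integers.
\end{cor}

\begin{proof}
For $\tau>0$, let $\Lambda\subset\R^{n+1}$ consist of the vectors
$(M(t\theta+z),\rho t)$ with $t\in\tau\Z$ and $z\in\Z^n$. Its dual
consists of the vectors
\[
 \Big(\frac hM,\ \frac{j/\tau-\langle h,\theta\rangle}\rho\Big),
 \qquad h\in\Z^n,\ j\in\Z.
\]
For small $\tau$, the nonzero ones have maximum norm at least $1$. By
Corollary~\ref{c:transfer}, $\Lambda$ has a point within $63$ of
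$(M\alpha,\rho t_0)$ in that norm. Take for $t_0$ the midpoint of the
interval.
\end{proof}

The example $\theta=(1,M)$, with $M$ an integer, shows that the order
$1/M$ is optimal.

\begin{remark}
Since the bound does not involve $n$, it passes to infinite sets by
compactness. Let $\theta_1,\theta_2,\dots$ be integers satisfying no
nontrivial finite relation with integer coefficients of absolute value at
most $126$. Taking $M=127$ and all $\alpha_i=1/2$, we find one $t$ for
which every $t\theta_i$ has distance at least $1/254$ from $\Z$. In
particular, such a sequence is never dense in the Bohr compactification
of~$\Z$.
\end{remark}

\section{Application to integer linear optimization}\label{s:app}

Consider a system $Ax\leq b$, where $A$ is a real $d\times n$ matrix of
rank $n$. Corollary~\ref{c:cube}, applied to $A\Z^n$, bounds the slack
which a real solution needs in order to guarantee an integral one. Under
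symmetry this bound becomes explicit.

\begin{thm}\label{t:ilp}
Let $G\leq\GL(n,\Z)$ act irreducibly on $\mathbb{Q}^n$. Suppose that for
each $g\in G$, the matrix $Ag$ arises from $A$ by permuting rows. Put
$D=\det(A^tA)^{1/(2n)}$. Then
\[
 \frac12\sqrt{\frac nd}\;D\ \leq\
 \max_{x\in\R^n}\min_{z\in\Z^n}\|A(x-z)\|_\infty\ \leq\ 63\,D.
\]
Thus, for arbitrary $b$, the system $Ax\leq b$ has an integral solution
whenever $Ax\leq b-63D\,\one$ has a real one.
\end{thm}

\begin{proof}
The group acts orthogonally on $\Lambda=A\Z^n$, so $\delta(\Lambda)=D$ by
Lemma~\ref{l:delta}(b). This gives the upper bound. By a theorem of
Ball~\cite{Ball}, an $n$-dimensional central section of $[-r,r]^d$ has
volume at most $(2r)^n(d/n)^{n/2}$. If its $\Lambda$-translates cover $F$,
this volume is at least $D^n$.
\end{proof}

A transitive permutation group of degree $d$ is a QI-group precisely when
it acts irreducibly on the rational span of
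$L=\Z^d\cap\one^\perp$. So for these groups the theorem applies within
each layer $\sum x_i=\text{const}$.

\begin{example}
Let $p$ be a prime and $\omega=e^{2\pi i/p}$. For a nonconstant vector
$a\in\Z^p$, put
\[
 \Nm a=\prod_{j=1}^{p-1}\Big|\sum_la_l\omega^{jl}\Big|\neq0.
\]
Let $A$ be the matrix whose rows are the cyclic shifts of $a$. Then $AL$
has determinant $\sqrt p\,\Nm a$. Hence every real point with integral
coordinate sum can be rounded within its layer so that each constraint
changes by at most $63(\sqrt p\,\Nm a)^{1/(p-1)}$. This is optimal up to
an absolute factor. The hard instances in~\cite[Section~6]{LS} are
obtained by multiplying with a high power of a unit. That makes the
entries of $A$ large, but leaves $\Nm a$ unchanged.
\end{example}

The same method makes the finiteness theorem \cite[Theorem~5.1]{LS}
quantitative for the cyclic group $C_p$. For nonconstant $z\in\Z^p$, the
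orbit polytope is a simplex of normalized volume $\Nm z$.

\begin{cor}
Every nonconstant core point $z$ of $C_p$ satisfies
$\Nm z\leq\sqrt p\,(60p)^{p-1}$.
\end{cor}

\begin{proof}
Let $B$ be the circulant matrix with first column $z$. It maps the
standard simplex bijectively onto the orbit polytope. The lattice
$\Lambda=\{v\in\one^\perp\mid Bv\in L\}$ is invariant under $C_p$, so
$\delta(\Lambda)^{p-1}=\sqrt p/\Nm z$. Suppose that
$\rho=60p\,\delta(\Lambda)<1$. Shrink the distribution of
Example~\ref{ex:simplex} towards its mean by the factor $\rho$. By
Theorem~\ref{t:main}, there is a $v\in\Lambda$ such that $e_1-v$ lies in
the relative interior of the standard simplex. Then $z-Bv$ is an integral
point in the relative interior of the orbit polytope, a contradiction.
\end{proof}

Doolittle, Katth\"an, Nill and Santos~\cite{DKNS} found core points
$(1,m,0,\dots,0,-m)^t$ with $m\geq p/2$ for all large primes $p$. These
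have $\Nm z\geq m^{p-1}$. So the largest value of $(\Nm z)^{1/(p-1)}$ on
core points has order exactly $p$.

We have not tried to optimize the constants. Our proof shows that a good
rounding exists, but it gives no efficient way to find one. It would be
interesting to know whether, in the situation of Theorem~\ref{t:ilp}, the
units of the centralizer can help with this.

\end{document}
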